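\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{Def}[thm]{Definition}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\lev}{\mathrm{level}}
\newcommand{\settle}{\mathtt{settle}}
\newcommand{\process}{\mathtt{process}}
\newcommand{\Gh}{\widehat{G}}

\title{Deterministic Dynamic Maximal Matching\\ in Sublinear Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that explicitly maintains a maximal matching in a fully dynamic graph with $n$ vertices and at most $m\ge n$ edges, in \emph{worst-case} update time $O(\min\{n^{2/3},m^{2/5}\}\cdot\log n)$. The best previous worst-case bound against an adaptive adversary was the $O(\sqrt m)$ of Neiman and Solomon (2013), which is linear in $n$ on dense graphs. We improve it by a polynomial factor at every density. The recent sublinear algorithms for this problem are amortized, as they periodically rebuild a structure that certifies maximality. We show how to rebuild such a structure one vertex at a time while it remains in use.
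\end{abstract}

\section{Introduction}

A matching is \emph{maximal} if no edge has two unmatched endpoints. Computing one is trivial. Maintaining one under edge updates is among the oldest problems in dynamic graph algorithms, and we study it in the following form.

\begin{Def}\label{def:problem}
A \emph{dynamic maximal matching algorithm} starts with an empty graph $G$ on a vertex set $V$ and receives edge insertions and deletions one at a time. It stores a single matching $M$, which must be maximal in $G$ after every update. Its \emph{worst-case update time} is the largest time it spends on one update, including all changes to $M$.
\end{Def}

If the updates are fixed in advance, randomized algorithms achieve constant amortized time \cite{BGS,Sol} and polylogarithmic worst-case time \cite{BDHSS,BFH}. These algorithms rely on the adversary not knowing which edges are matched. Deterministic algorithms have no such advantage, and neither do randomized ones whose output influences later updates.

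One response has been to relax maximality. Bhattacharya, Kiss, Sidford and Wajc \cite{BKSW} round dynamic fractional matchings to deterministically maintain an $\varepsilon$-\emph{almost} maximal matching in amortized time $\tilde O(\varepsilon^{-3}\log n)$. Such a matching becomes maximal once $\varepsilon\mu(G)$ vertices are discarded, where $\mu(G)$ is the maximum matching size. Rounding more accurately does not lead to fast algorithms for true maximality. That would require $\varepsilon<1/\mu(G)$, and the same paper shows that rounding needs $\Omega(1/\varepsilon)$ changes per update.

For true maximality, the deterministic $O(\sqrt m)$ worst-case bound of Neiman and Solomon \cite{NS} stood for over a decade. On dense graphs it is no better than scanning the neighborhoods of the updated edge's endpoints. Bernstein, Bhattacharya, Kiss and Saranurak \cite{BBKS} obtained the first sublinear bounds: $\tilde O(n^{8/9})$ deterministically, and $\tilde O(n^{3/4})$ with randomization against an adaptive adversary. Chuzhoy, Khanna and Song \cite{CKS} improved this to $n^{1/2+o(1)}$, deterministically. All three bounds are amortized. This leaves a basic question: \emph{can every single update be handled in sublinear time?} We show that it can.

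\subsection{Our Contributions}

\begin{thm}\label{thm:main}
Let $n\le m\le n^2$ be given. There is a deterministic dynamic maximal matching algorithm for general graphs with $n$ vertices and at most $m$ edges at any time, with $O(n)$ initialization time and worst-case update time
\[
O\big(\min\{n^{2/3},\,m^{2/5}\}\cdot\log n\big).
\]
Each update changes $O(\min\{n^{1/3},m^{1/5}\})$ edges of the matching.
\end{thm}

To our knowledge, this is the first $o(n)$ worst-case bound against an adaptive adversary, even with randomization. For $m\le n^{5/4-\Omega(1)}$, it is also polynomially smaller than the amortized bounds stated in \cite{BBKS,CKS}.

\paragraph{What remains open.}
The ultimate goal for this problem is polylogarithmic deterministic update time, and Theorem~\ref{thm:main} falls well short of it. On dense graphs, our worst-case exponent $2/3$ is also larger than the amortized exponent $1/2$ of \cite{CKS}.

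\subsection{Our Approach in a Nutshell}\label{sec:nutshell}

Here we take $G$ to be dense and let $z=n^{2/3}$.

\medskip\noindent\textbf{The amortized approach.}
We build on the basic \emph{subgraph system} of \cite{CKS}. It consists of a subgraph $H$ of maximum degree $z$, a set $S$ of vertices of degree exactly $z$ in $H$, and the remaining set $U$. A typical color class of an edge coloring of $H$ covers nearly all of $S$, so the few free vertices of $S$ can be searched by brute force. Edge switching ensures that each vertex of $U$ has only $O(z)$ neighbors that lie in $U$ or are joined to $U$ by $H$. It can afford to tell these neighbors whether it is free. Any other vertex that needs a partner takes one from $U$, and the displaced vertex is then usually one of the well-informed ones. All of these ideas are from \cite{CKS}.

Deletions wear $H$ down, so the system is periodically rebuilt. It is not enough to do so in the background, because the matching must also be moved from the old system to the new one. Halfway through that move, some free vertices belong to the old set $U$ and others to the new one. There can be $\Theta(n^2)$ edges between these two sets, and neither system covers them.

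\medskip\noindent\textbf{Rebuilding in place.}
We keep one system and revise it vertex by vertex. The set $U$ has two generations, the vertices already revised in the current round and those not yet revised. Every vertex has one of three \emph{ranks}, which says which generations keep it informed. A vertex may take a partner from a generation that does not inform it, and the displaced vertex then has smaller rank. So rematching displaces at most two vertices.

The revision is a single greedy pass. It lowers the number of vertices that need to be informed on demand, one vertex at a time. As a result, a step of the pass harms the current matching in only $O(1)$ places, and there is never a moment at which one system replaces another.

\medskip\noindent\textbf{Short repairs.}
We measure the harm by the number of \emph{flaws}, which are vertices of $S$ that are free or unsuitably matched. Repairing a flaw can displace other vertices and so create new flaws. We show that whenever there are $\gg z$ flaws, there are many disjoint alternating segments of length $O(n^{1/3})$, each removing more flaws than it creates. Flipping a constant number of these per update keeps the number of flaws at $O(z)$.

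\subsection{Related Work}

The first nontrivial deterministic algorithm for the problem is due to Ivkovi\'c and Lloyd \cite{IL}. Almost-maximal matchings were studied in \cite{PS,CS,BKSW}, among others. Having free vertices notify their out-neighbors in a low out-degree orientation goes back to \cite{NS}. We use the degree-splitting routine that underlies the rounding algorithms of \cite{BKSW} to thin $H$ before coloring it. Gradually transforming one matching into another was studied in \cite{SS} for approximate matchings, where intermediate matchings need not be maximal.

\subsection{Paper Outline}

Section~\ref{sec:prelims} fixes parameters and collects tools. Section~\ref{sec:settle} shows how to restore maximality when there are few flaws, assuming two invariants. Section~\ref{sec:planner} gives the background process that maintains these invariants. Section~\ref{sec:repair} keeps the number of flaws small and proves Theorem~\ref{thm:main}.

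\section{Preliminaries}\label{sec:prelims}

\noindent\textbf{Assumptions and Model.}
We work in the word RAM model and store sets in balanced search trees. An \emph{operation} is a step taking $O(\log n)$ time. The graph $G$ is simple. Each insertion creates a new edge record, so an edge that is deleted and reinserted counts as a new edge. An edge is \emph{live} until it is deleted. Records carry insertion and deletion times, so we can test whether an edge was live at any past time. A vertex is \emph{free} if $M$ does not cover it.

\paragraph{Parameters.}
Let $q\ge2$ be the smallest power of two that is at least $\min\{n^{1/3},(2m)^{1/5}\}$, and let $z:=q^2$. Our aim is $O(z)$ operations per update. Either $q^3\ge n$ or $q^5\ge 2m$, and in both cases $n\le m\le n^2$ gives the following.

\begin{obs}\label{obs:heavy}
We have $n,m\le q^6$. At any time, at most $q^3$ vertices have degree at least $z$ in $G$.
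\end{obs}

\paragraph{Time scales.}
A \emph{slot} is $z$ consecutive updates, a \emph{window} is three slots, an \emph{epoch} is $q$ windows, and a \emph{round} is $5q$ epochs. So an epoch has $3q^3$ updates and a round has $r:=15q^4$ updates. The \emph{snapshot} of a round is the graph $G$ at its start. Before the first round we imagine a round $0$ whose snapshot is empty.

An edge is \emph{recent} if it was inserted by one of the last $2r$ updates. A live edge that is not recent belongs to the snapshots of both the current and the previous round.

When an edge is inserted, we direct it out of the endpoint with fewer outgoing live recent edges, breaking ties arbitrarily.

\begin{lem}\label{lem:orient}
Every vertex has $O(z)$ outgoing live recent edges at all times.
\end{lem}
\begin{proof}
Suppose $u$ has $k$ such edges. When each of the last $\lfloor k/2\rfloor$ of them was inserted, $u$ already had at least $\lceil k/2\rceil$. Hence so did the other endpoint. These endpoints are distinct, and all edges counted were inserted within the last $4r$ updates. Thus $\lfloor k/2\rfloor\lceil k/2\rceil\le 4r$, and $k=O(\sqrt r)=O(z)$.
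\end{proof}

\subsection{Splitting and Coloring}

We use two known static algorithms, both deterministic.

\begin{prop}[Degree splitting, see {\cite[Section 2.1]{BKSW}}]\label{prop:split}
The edges of a simple graph $K$ can be split in $O(|E(K)|)$ time into two subgraphs, in each of which every vertex $v$ has degree within $1$ of $\deg_K(v)/2$.
\end{prop}

\begin{prop}[Gabow et al.\ \cite{GNKLT}]\label{prop:color}
The edges of a simple graph $K$ with maximum degree at most $\Delta$ and no isolated vertices can be partitioned into $\Delta+1$ matchings in $O(|E(K)|\,\Delta\log |V(K)|)$ time.
\end{prop}

\begin{cor}\label{cor:classes}
Let $K$ be a simple graph on $V$ of maximum degree at most $z$, all of whose edges touch a set of $O(q^3)$ vertices. In $O(q^5)$ operations we can find $q+3$ edge-disjoint matchings in $K$ such that every vertex $v$ is covered by at least $\deg_K(v)/q-2$ of them.
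\end{cor}
\begin{proof}
The graph has $O(q^5)$ edges. Apply Proposition~\ref{prop:split} $\log_2q$ times, keeping one half each time. The errors sum to less than $1+\frac12+\frac14+\dots=2$, so every final degree is within $2$ of $\deg_K(v)/q$. The result has maximum degree at most $q+2$ and $O(q^4)$ edges. Now apply Proposition~\ref{prop:color}.
\end{proof}

\section{Restoring Maximality When Flaws Are Few}\label{sec:settle}

This section describes the part of the algorithm that responds to updates. It reads vertex labels, which Section~\ref{sec:planner} maintains.

\subsection{Labels and Invariants}

The vertices are partitioned into sets $U$ and $S$. Each $u\in U$ has $\lev(u)\in\{1,2\}$. Each $a\in V$ has $\rank(a)\in\{1,2,3\}$, and \emph{every vertex of $U$ has rank $1$}.

\begin{Def}\label{def:flaw}
An edge is \emph{illegal} if it can be written as $ua$ with $u\in U$ and $\rank(a)>\lev(u)$. Otherwise it is \emph{legal}. A \emph{flaw} of a matching $N$ is a vertex of $S$ not covered by a live legal edge of $N$. We write $f(N)$ for the number of flaws of $N$.
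\end{Def}

An illegal edge has one endpoint in $U$ and one in $S$. So the number of illegal edges of $M$ plus the number of free vertices of $S$ equals $f(M)$.

\paragraph{Watched edges.}
Each $u\in U$ stores a set $\Lambda(u)$ of at most $z$ live edges incident to it. We regard these as \emph{arcs} out of $u$. Every live recent edge is also an arc, directed as in Lemma~\ref{lem:orient}. An edge is \emph{watched} if it is an arc in at least one direction.

Each vertex $a$ stores the set $\Phi(a)$ of arcs into $a$ from free vertices. Out-degrees are $O(z)$, so these sets can be updated in $O(z)$ operations when a vertex becomes free or matched. We also store the set of free vertices of $S$.

\paragraph{Lists.}
Each vertex $a$ stores two sets $L_1(a)$ and $L_2(a)$ of its neighbors along live edges. There is a set $X$ of at most two vertices \emph{in transit}, whose entries in these sets may be out of date. The following invariants will hold at all times.

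\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} Every live edge $ua$ with $u\in U$ and $\rank(a)\le\lev(u)$ is watched.
\item\label{I2} Let $u\notin X$. If $u\in L_i(a)$, then $u\in U$ and $\lev(u)=i$. Conversely, if $u\in U$ has level $i$ and $ua$ is a live edge that is not recent, then $u\in L_i(a)$.
\end{enumerate}

\subsection{The $\settle$ Subroutine}

For a free vertex $a$, the procedure $\settle(a)$ does the following.

\begin{enumerate}
\item Look for a free neighbor of $a$ along the arcs of $\Phi(a)$, along the arcs out of $a$, among the free vertices of $S$, and in $X$. If there is one, match $a$ to it and return.
\item Scan the sets $L_i(a)$ with $i<\rank(a)$ until reaching a vertex $u\notin X$ that is free or is matched by a legal edge. If there is none, return.
\item If $u$ is free, match $a$ to $u$. Otherwise let $ua'\in M$, replace $ua'$ by $ua$, and call $\settle(a')$.
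\end{enumerate}

Call a live edge \emph{uncovered} if both its endpoints are free.

\begin{lem}\label{lem:settle}
Assume \ref{I1} and \ref{I2}. A call to $\settle(a)$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every edge uncovered after the call was uncovered before it, and is not incident to $a$.
\item At most six vertices change partner, and $f(M)$ increases by at most $2$. If $a\in U$, then $f(M)$ does not increase.
\item The call takes $O(z+f(M))$ operations.
\end{enumerate}
\end{lem}
\begin{proof}
If Step 3 recurses, then $ua'$ is legal, so \ref{I2} gives $\rank(a')\le\lev(u)<\rank(a)$. Hence there are at most two recursive calls, and none if $a\in U$.

(a) Suppose the call returns in Step 2, and let $w$ be a free neighbor of $a$. Step 1 did not find $w$, so $w\in U\setminus X$ and $wa$ is not watched. In particular, $wa$ is not recent. By \ref{I1}, $\lev(w)<\rank(a)$. Then by \ref{I2}, $w$ lies in a set scanned in Step 2, a contradiction. So $a$ has no free neighbor in this case.

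In every other case $a$ gets matched. The only vertex that becomes free is $a'$, if there is one, and the claim follows by induction.

(b) Each of the at most three calls involves its own vertex and one partner. Matching two free vertices creates no flaw. Replacing $ua'$ by $ua$ can create a flaw only at $a'$, because $a$ was free and $u\in U$.

(c) Step 1 takes $O(z+f(M))$ operations. Each entry passed over in Step 2 is in $X$ or is the endpoint in $U$ of an illegal edge of $M$, so there are at most $f(M)+2$ of them. Finally, $O(1)$ vertices become free or matched, at a cost of $O(z)$ each.
\end{proof}

\paragraph{Handling an update.}
At each update, we first remove the arc of the edge that has just stopped being recent, if there is one.

On an insertion, we direct the new edge, and add it to $M$ if both endpoints are free.

On a deletion, we remove the edge from the arcs and from the sets $\Lambda$, $\Phi$ and $L_i$. If it was in $M$, we remove it from $M$. We then call $\settle$ on each endpoint in turn, if it is still free.

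Lemma~\ref{lem:settle} immediately gives the following.

\begin{cor}\label{cor:update}
Assume \ref{I1} and \ref{I2}. Handling an update keeps $M$ maximal and takes $O(z+f(M))$ operations. It changes the partners of at most $12$ vertices and increases $f(M)$ by at most $6$.
\end{cor}

\section{Rebuilding in Place}\label{sec:planner}

The labels are maintained by a sequential background program, the \emph{planner}. It never changes $M$. Besides the invariants, it guarantees that $S$ is nearly saturated by a graph of legal edges, from which Section~\ref{sec:repair} draws repairs.

\subsection{The Planner}

The planner keeps its own graph $\Gh$, which is a past version of $G$, and a subgraph $H\subseteq\Gh$ of maximum degree at most $z$. A vertex is \emph{saturated} if it has degree $z$ in $H$. We let $D$ be the set of unsaturated vertices.

During a round, the planner \emph{renews} some vertices and \emph{demotes} others, and records the round in which it did so. These records determine the labels:
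\[
\lev(u)=\begin{cases}2&\text{if $u$ was renewed in the current round,}\\1&\text{otherwise,}\end{cases}
\qquad (u\in U)
\]
\[
\rank(a)=\begin{cases}3&\text{if $a$ was demoted in the current round,}\\2&\text{if not, but $a$ was demoted in the previous round,}\\1&\text{otherwise.}\end{cases}
\qquad (a\in S)
\]
Initially $\Gh$ and $H$ are empty, $U=V$, and every vertex counts as renewed in round $0$.

We will see that all of $U$ has level $2$ when a round ends. At that moment the round counter advances, and all these vertices drop to level $1$. The sets $L_1(a)$ and $L_2(a)$ are addressed by the parity of the counter, so they exchange roles. This takes constant time.

In each round the planner runs three stages.

\begin{description}
\item[Replay.] Apply the $r$ updates of the previous round to $\Gh$, in order, so that $\Gh$ becomes the current snapshot. A deleted edge is also removed from $H$. An inserted edge that is still live is entered in the sets $L_i$, according to the labels of its endpoints.
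\item[Phase 1.] Call $\process(v)$ for each $v$ that is in $D\cap S$ after the replay, unless it is saturated by the time of its turn.
\item[Phase 2.] While some $v\in U$ has level $1$, call $\process(v)$.
\end{description}

The procedure $\process(v)$ goes once through the neighbors $a$ of $v$ in $\Gh$, and stops as soon as $v$ is saturated. It skips $a$ if $va\in H$ or if $a$ was already demoted in this round. Otherwise it takes the first applicable step below.

\begin{description}
\item[Fill.] If $a\in D$, add $va$ to $H$.
\item[Switch.] If $aw\in H$ for some $w\in D$, replace $aw$ by $va$ in $H$.
\item[Demote.] Otherwise, demote $a$.
\end{description}

A vertex of $U$ that becomes saturated in one of these steps immediately \emph{exits} to $S$, and its set $\Lambda$ is emptied.

If $v$ is still unsaturated at the end, it is \emph{renewed}. This means that it is placed in $U$ at level $2$, and $\Lambda(v)$ becomes the set of live edges of $H$ at $v$. If $v$ was in $S$, we call this an \emph{entry}.

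\paragraph{Implementation.}
A step that changes labels is executed without interruption, together with its changes to $\Lambda$, $\Phi$ and the set of free vertices of $S$. This takes $O(z)$ operations.

A step renews or moves at most two vertices, which it puts in $X$. The planner next goes through their edges in $\Gh$, corrects their entries in the sets $L_i$ along the live ones, and empties $X$. Only then does it take another step. This correction can be interrupted by updates.

To implement Switch, each vertex stores its $H$-neighbors in $D$. These sets are recomputed after the replay and updated whenever $H$ or $D$ changes.

\subsection{Analysis of the Planner}

We assume for now that the planner finishes each round's work within that round. Lemma~\ref{lem:time} gives a schedule that achieves this.

\begin{lem}\label{lem:basic}
We always have $U\subseteq D$. From the end of the replay to the end of the round, the following hold.
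\begin{enumerate}[label=(\alph*)]
\item The set $D$ only shrinks.
\item A vertex demoted in this round is saturated and has no $H$-neighbor in $D$.
\item When $v$ is renewed, each of its neighbors in $\Gh$ is an $H$-neighbor of $v$ or has been demoted in this round.
\item After Phase 1 we have $U=D$. After Phase 2, all of $U$ has level $2$.
\end{enumerate}
\end{lem}
\begin{proof}
The replay only lowers degrees in $H$. Only unsaturated vertices join $U$, and vertices exit when saturated. So $U\subseteq D$.

The only step that lowers a degree is Switch, and it lowers that of $w\in D$. This gives (a).

Statement (b) holds at the moment of demotion. Afterwards $D$ only shrinks, and the demoted vertex gains no edge, since it is neither processed nor used in Fill or Switch.

For (c), note that $w\ne v$ in Switch, since $va\notin H$. So $v$ loses no edge while it is processed. Each neighbor is skipped, joined to $v$, or demoted.

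For (d), a processed vertex ends up saturated or renewed, and by (a) no vertex joins $D$.
\end{proof}

\begin{lem}\label{lem:inv}
Invariants \ref{I1} and \ref{I2} hold at all times.
\end{lem}
\begin{proof}
The entries of the sets $L_i$ are kept correct for all live edges of $\Gh$, except for vertices in transit. A live edge that is not recent is in $\Gh$, even during the replay. When the counter advances, all of $U$ has level $2$, so the exchange of roles is correct. This proves \ref{I2}.

For \ref{I1}, consider a live edge $ua$ with $u\in U$ and $\rank(a)\le\lev(u)$. If it is recent, it is watched. Otherwise it lies in the current and previous snapshots. By Lemma~\ref{lem:basic}(c), it is in $\Lambda(u)$ unless $a$ was demoted in the round of $u$'s last renewal. There are three cases.

If $\lev(u)=2$, that round is the current one. The vertex $a$ lies in $U$ or has rank at most $2$. Either way it has not been demoted in this round, since demoted vertices are saturated. So $ua\in\Lambda(u)$.

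If $\lev(u)=1$ and $a\in U$ has level $2$, the first case applies with $u$ and $a$ exchanged.

In the remaining case, $u$ was last renewed in the previous round. Either $a\in S$ has rank $1$, or $a\in U$ has level $1$ and was therefore unsaturated at the end of that round. Either way $a$ was not demoted in that round, so $ua\in\Lambda(u)$.
\end{proof}

We call entries, exits and demotions \emph{costly changes}. The next lemma explains why the matching can follow the planner.

\begin{lem}\label{lem:costly}
For any fixed matching $N$, a costly change increases $f(N)$ by at most $1$, and other label changes do not increase it. Each round has at most $3q^3$ costly changes, and $|S|\le2q^3$ at all times.
\end{lem}
\begin{proof}
A costly change at $v$ affects only the membership of $v$ in $S$ and the legality of edges at $v$. An entry can create a flaw only at the partner of $v$. An exit or a demotion can create a flaw only at $v$ itself: if the edge of $N$ at $v$ is illegal afterwards, its other endpoint is in $U$.

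Raising a level from $1$ to $2$ makes no edge illegal. When the counter advances, a legal edge $ua$ with $u\in U$ and $a\in S$ has $\rank(a)\le2$. So $a$ was not demoted in the round that is ending, and it now has rank $1$. The edge stays legal.

A vertex that enters was saturated at the end of the previous round. A vertex that exits or is demoted is saturated in the current snapshot. Each vertex undergoes each kind of change at most once per round. By Observation~\ref{obs:heavy}, each kind therefore occurs at most $q^3$ times. Likewise, every vertex of $S$ has degree at least $z$ in the current or the previous snapshot.
\end{proof}

\begin{lem}\label{lem:time}
There is an absolute constant $C_0$ such that the planner finishes within the round under the following schedule. In each epoch it runs until it has performed $C_0q^5$ operations or made at least $z$ costly changes, or until it is done. Under this schedule it makes at most $z+1$ costly changes per epoch.
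\end{lem}
\begin{proof}
The replay and the recomputation after it take $O(r+n+m)$ operations. In a round, each vertex is processed at most once, leaves $D$ at most once, and is in transit at most twice. Each of these costs $O(1)$ operations plus $O(1)$ per incident edge of the current or previous snapshot. By Observation~\ref{obs:heavy}, the total is at most $C_0q^6$ for a suitable $C_0$.

So at most $q$ epochs end by the first condition. By Lemma~\ref{lem:costly}, at most $3q$ end by the second. A round has $5q$ epochs, so the planner finishes. Finally, one step makes at most two costly changes.
\end{proof}

The last lemma of this section says that $H$ remains useful even in the middle of a rebuild.

\begin{lem}\label{lem:support}
Let $H^\circ$ consist of the live legal edges of $H$. At all times,
\[
\sum_{v\in S}\big(z-\deg_{H^\circ}(v)\big)\le 8r+z=O(q^4).
\]
\end{lem}
\begin{proof}
Let $S_0$ be the set $S$ at the start of the round. By Lemma~\ref{lem:basic}(d), it is exactly the set of saturated vertices at that time. Let $\delta:=\sum_{v\in S_0}(z-\deg_H(v))$.

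\emph{Missing degree.} The replay removes at most $r$ edges, so it leaves $\delta\le2r$. In Phase 1 the processed vertex is in $S_0$. A Fill therefore decreases $\delta$, and a Switch does not increase it. Hence $\delta\le2r$ throughout Phase 1, and \emph{Phase 1 has at most $2r$ Fill steps}. The vertices of $S\setminus S_0$ are saturated, and in Phase 2 all of $S$ is saturated. So $\sum_{v\in S}(z-\deg_H(v))\le2r$ at all times.

\emph{Edges that are not live.} These were deleted in the current or previous round. There are at most $2r$ of them, and they contribute at most $4r$.

\emph{Illegal edges.} Let $ua\in H$ be illegal, with $u\in U$ and $a\in S$. Since $u\in D$, Lemma~\ref{lem:basic}(b) shows that $a$ was not demoted in this round. So $\rank(a)=2$ and $\lev(u)=1$. Thus $a$ was demoted in the previous round, and $u$ was in $D$ at the end of that round. By Lemma~\ref{lem:basic}(b) again, $ua$ was not in $H$ at that time. It was therefore added in this round, by $\process(u)$ or by $\process(a)$.

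In the first case, $\process(u)$ is still running, as $u$ has level $1$. This accounts for at most $z$ edges. In the second case, $a\in S_0$, so the edge was added in Phase 1. It was added by a Fill, because $u\in D$. This accounts for at most $2r$ edges.

Each illegal edge has one endpoint in $S$, so these edges contribute at most $2r+z$.
\end{proof}

\section{Keeping the Flaws Few}\label{sec:repair}

It remains to keep $f(M)=O(z)$. After handling each update as in Section~\ref{sec:settle}, the algorithm does some background work, which depends on the slot of the current window.

\begin{description}
\item[First slot.] Advance the \emph{job} of the current epoch (Section~\ref{sec:job}) by $O(z)$ operations.
\item[Second slot.] Advance the computation of a list of repairs (Section~\ref{sec:runs}) by $O(z)$ operations.
\item[Third slot.] Try a constant number of repairs from this list (Section~\ref{sec:exec}).
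\end{description}

The round counter advances between windows, and the planner runs only in first slots. So \emph{the labels do not change during the second and third slots of a window.}

\subsection{A Reference Matching}\label{sec:job}

The job of an epoch first runs the planner as scheduled in Lemma~\ref{lem:time}. It then takes the graph $K$ of edges of $H^\circ$ that touch $S$, as of the moment the planner paused. It applies Corollary~\ref{cor:classes} to $K$, obtaining matchings $N_1,\dots,N_{q+3}$ for use in the next epoch. In the first epoch we use empty matchings.

Since $|S|\le2q^3$, each $N_j$ has at most $2q^3$ edges, and the job takes $O(q^5)$ operations. The first slots of an epoch contain $q^3$ updates, so $O(z)$ operations per update suffice.

\begin{lem}\label{lem:ref}
There is an absolute constant $c_0$ such that, at all times, one of the matchings in use has $f(N_j)\le c_0z$.
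\end{lem}
\begin{proof}
When the planner paused, all edges of $K$ were live and legal. By Corollary~\ref{cor:classes} and Lemma~\ref{lem:support}, at that moment
\[
\sum_j f(N_j)\le\sum_{v\in S}\Big(q+5-\frac{\deg_K(v)}{q}\Big)=5|S|+\frac1q\sum_{v\in S}\big(z-\deg_{H^\circ}(v)\big)=O(q^3).
\]
For the empty matchings of the first epoch, the sum starts at $0$, since $S$ is initially empty.

From then until the end of their use, there are at most $6q^3$ updates and at most $z+1$ costly changes. The matchings are edge-disjoint, so a deletion adds at most $2$ to the sum. A costly change adds at most $q+3$, by Lemma~\ref{lem:costly}. Hence the sum stays $O(q^3)$, and its smallest term is $O(q^2)$.
\end{proof}

\subsection{Short Repairs}\label{sec:runs}

Fix a window. Let $t_0$ be the start of its second slot, and let $M_0$ be the matching $M$ at time $t_0$. In this subsection, liveness and flaws refer to time $t_0$, and a flaw means a flaw of $M_0$. We can read $M_0$ later by saving each vertex's old partner when it first changes after $t_0$.

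Choose $j$ minimizing $f(N_j)$, and let $N$ consist of the live legal edges of $N_j$. By Lemma~\ref{lem:ref}, at most $c_0z$ vertices of $S$ are not covered by $N$.

The components of $M_0\triangle N$ are alternating paths and cycles. We traverse each component and cut its sequence of $N$-edges into \emph{runs} of consecutive edges. A run is closed as soon as it has $q$ edges or its endpoints include at least seven flaws. The remaining edges of the component, if any, form a last run. Runs are vertex-disjoint, and each contains at most eight flaws.

To \emph{flip} a run $P$ is to remove the matching edges that touch $V(P)$ and add the edges of $P$. The vertices outside $V(P)$ that lose their partners are \emph{released}. Consecutive edges of $P$ are joined by edges of $M_0$. So flipping $P$ in $M_0$ releases at most two vertices, and at most two vertices of $V(P)$ were free.

\begin{Def}
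A run is \emph{good} if it contains at least seven flaws, or if it contains a flaw and flipping it in $M_0$ releases no vertex of $S$.
\end{Def}

\begin{lem}\label{lem:runs}
There are at least $\big(f(M_0)-(9c_0+32)z\big)/16$ good runs, and all good runs can be listed in $O(q^4)$ operations.
\end{lem}
\begin{proof}
All but $c_0z$ flaws are covered by $N$. The edge of $N$ at a flaw is legal, so it is not in $M_0$. Hence all but $c_0z$ flaws lie in runs.

Let $g$ be the number of good runs. A run that contains a flaw and is not good is of one of three types.
\begin{enumerate}[label=(\roman*)]
\item It has $q$ edges. There are at most $|N|/q\le2z$ such runs.
\item It is the last of several runs in its component. The run before it is good or has $q$ edges, so there are at most $g+2z$ such runs.
\item It is the only run in its component, and it releases a vertex of $S$. That vertex is an end of the component and is not covered by $N$. There are at most $c_0z$ such runs.
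\end{enumerate}
Therefore $f(M_0)-c_0z\le8\,(2g+4z+c_0z)$, which gives the bound.

Choosing $j$ takes $O(q^3)$ operations for each of the $q+3$ matchings. Traversing the components that contain an edge of $N$ takes $O(|N|)=O(q^3)$ operations.
\end{proof}

The second slot has $z$ updates, so $O(z)$ operations per update suffice to compute this list.

\subsection{Applying the Repairs}\label{sec:exec}

After each update of the third slot, we examine the next $286$ good runs in the list, or as many as remain. A run is \emph{intact} if all its edges are still live and none of its vertices has changed partner since $t_0$. If the run is intact, we \emph{execute} it. That is, we flip it in $M$ and then call $\settle$ on each released vertex in turn, if it is still free.

\begin{lem}\label{lem:execute}
Executing an intact good run $P$ keeps $M$ maximal and decreases $f(M)$ by at least $1$. It changes $O(q)$ edges of $M$ and the partners of at most $12$ vertices outside $V(P)$. It takes $O(z+f(M))$ operations.
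\end{lem}
\begin{proof}
The run is intact and the labels have not changed. So it has the same flaws, and releases the same vertices, as at time $t_0$.

After the flip, every uncovered edge is incident to a released vertex. Lemma~\ref{lem:settle}(a) then shows that maximality is restored.

The flip removes all flaws in $V(P)$. By Lemma~\ref{lem:settle}(b), a released vertex of $U$ adds no flaw. A released vertex of $S$ adds at most three: itself, and two through $\settle$. So the net change is at most $-7+6$ for the first kind of good run, and at most $-1$ for the second.

The flip changes $O(q)$ edges, but only $O(1)$ vertices switch between free and matched. The remaining claims follow from Lemma~\ref{lem:settle}(b) and (c).
\end{proof}

\begin{lem}\label{lem:flaws}
At all times, $f(M)=O(z)$.
\end{lem}
\begin{proof}
Consider the period from time $t_0$ of one window to time $t_0$ of the next. It contains $3z$ updates and at most $z+1$ costly changes. By Corollary~\ref{cor:update} and Lemma~\ref{lem:costly}, these add at most $18z+z+1\le20z$ flaws. Executions only decrease $f(M)$.

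Let $c_1:=16\cdot286+9c_0+32$, and suppose that $f(M)\ge c_1z$ at the start of the period. By Lemma~\ref{lem:runs}, the third slot examines $286z$ good runs. Say that $x$ of them are executed.

Runs are vertex-disjoint. So each of the $2z$ updates in the second and third slots stops at most $13$ runs from being intact: at most $12$ through changes of partner, and one through the deleted edge. Each execution stops at most $12$ other runs from being intact. Hence
\[
x\ge286z-26z-12x,\qquad\text{so}\qquad x\ge20z.
\]
By Lemma~\ref{lem:execute}, $f(M)$ is then no larger at the end of the period than at its start.

At time $t_0$ of the first window, $f(M)\le20z$. By induction, $f(M)\le(c_1+20)z$ at the start of every period. Therefore $f(M)\le(c_1+40)z+O(1)$ at all times.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Initialization creates empty sets for each vertex, in $O(n)$ time.

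Invariants \ref{I1} and \ref{I2} always hold, by Lemmas~\ref{lem:inv} and~\ref{lem:time}. The matching changes only when an update is handled or a run is executed. By Corollary~\ref{cor:update} and Lemma~\ref{lem:execute}, it is maximal after every update.

By Lemma~\ref{lem:flaws}, handling an update takes $O(z)$ operations. Background work in the first two slots takes $O(z)$ operations per update, including any uninterrupted planner step. In the third slot we examine $O(1)$ runs of at most $q$ edges each, and every execution takes $O(z)$ operations.

So every update takes $O(q^2\log n)$ time and changes $O(q)$ edges of $M$. The theorem follows, since $q=O(\min\{n^{1/3},m^{1/5}\})$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGS} S.~Baswana, M.~Gupta and S.~Sen. Fully dynamic maximal matching in $O(\log n)$ update time. FOCS 2011.
\bibitem{BDHSS} S.~Behnezhad, M.~Derakhshan, M.~Hajiaghayi, C.~Stein and M.~Sudan. Fully dynamic maximal independent set with polylogarithmic update time. FOCS 2019.
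\bibitem{BBKS} A.~Bernstein, S.~Bhattacharya, P.~Kiss and T.~Saranurak. Deterministic dynamic maximal matching in sublinear update time. STOC 2025. arXiv:2504.20780.
\bibitem{BFH} A.~Bernstein, S.~Forster and M.~Henzinger. A deamortization approach for dynamic spanner and dynamic maximal matching. SODA 2019.
\bibitem{BKSW} S.~Bhattacharya, P.~Kiss, A.~Sidford and D.~Wajc. Near-optimal dynamic rounding of fractional matchings in bipartite graphs. STOC 2024.
\bibitem{CS} M.~Charikar and S.~Solomon. Fully dynamic almost-maximal matching: breaking the polynomial barrier for worst-case time bounds. ICALP 2018. arXiv:1711.06883.
\bibitem{CKS} J.~Chuzhoy, S.~Khanna and J.~Song. A faster deterministic algorithm for fully dynamic maximal matching. STOC 2026. arXiv:2605.00797.
\bibitem{GNKLT} H.~N.~Gabow, T.~Nishizeki, O.~Kariv, D.~Leven and O.~Terada. Algorithms for edge-coloring graphs. Technical report, Tohoku University, 1985.
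\bibitem{IL} Z.~Ivkovi\'c and E.~L.~Lloyd. Fully dynamic maintenance of vertex cover. WG 1993.
\bibitem{NS} O.~Neiman and S.~Solomon. Simple deterministic algorithms for fully dynamic maximal matching. STOC 2013. arXiv:1207.1277.
\bibitem{PS} D.~Peleg and S.~Solomon. Dynamic $(1+\varepsilon)$-approximate matchings: a density-sensitive approach. SODA 2016.
\bibitem{SS} N.~Solomon and S.~Solomon. A generalized matching reconfiguration problem. ITCS 2021.
\bibitem{Sol} S.~Solomon. Fully dynamic maximal matching in constant update time. FOCS 2016. arXiv:1604.08491.
\end{thebibliography}

\end{document}
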